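# Mean values of long Dirichlet polynomials without small prime factors

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give a method for bounding the mean square of long Dirichlet polynomials supported on integers with no small prime factors. It shows that the Lindelöf hypothesis can replace the Riemann hypothesis in Selberg's theorem on primes in almost all short intervals. For the Hecke eigenvalues of a holomorphic newform we obtain the full range $h/\log^2X\to\infty$, and for the primes themselves $h\geq(\log X)^{2+\delta}$. Unconditionally, we extend the Matomäki–Radziwiłł theorem to integers with no prime factor below a small power of $X$.

## 1. Introduction

The mean value theorem of Montgomery and Vaughan [MV1] gives
$$\int_{-T}^{T}\Big|\sum_{X<n\leq 2X}\frac{a(n)}{n^{1+it}}\Big|^2dt\ll (T+X)\sum_{X<n\leq 2X}\frac{|a(n)|^2}{n^2}.$$
For a long polynomial the term $X$ dominates. If $a=\Lambda-1$ and $T\leq X/\log X$, the bound is $O(\log X)$, and a sieve improves it to $O(1)$. To reach $o(1)$ is essentially to prove the prime number theorem in almost all intervals of length $h=X/T$.

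On the Riemann hypothesis (RH), Selberg [S] did this whenever $h/\log^2X\to\infty$. Heap [He] used RH to evaluate mean values of weighted long polynomials over primes without correlation sums, and asked whether RH and the weights could be removed.

Much less is known under weaker assumptions. Unconditionally one may take $h=X^{2/15+\varepsilon}$, by Guth and Maynard [GM]. The Lindelöf hypothesis gives $h=X^\varepsilon$ through Ingham's density theorem [I], and the $t^\varepsilon$ in the hypothesis stops that argument there. Maynard and Pratt [MP] reached $\exp((\log\log X)^C)$ assuming that the zeros lie on finitely many vertical lines. On the Lindelöf hypothesis, Matomäki and Teräväinen [MT, §6] reached $(\log X)^{2+\varepsilon}$ for products of two primes, one of them smaller than $h$.

We show that the loss of $X^\varepsilon$ can be removed even when there is no small prime factor. By the Lindelöf hypothesis for $L(s)$ we mean $L(\frac12+it)\ll_\varepsilon(1+|t|)^\varepsilon$ for all $\varepsilon>0$.

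**Theorem 1.** *Let $\lambda(n)$ be the normalised Hecke eigenvalues of a fixed holomorphic cuspidal newform, and assume the Lindelöf hypothesis for $L(s)=\sum\lambda(n)n^{-s}$. If $T=o(X/\log^2X)$, then*
$$\int_{-T}^{T}\Big|\sum_{X<p\leq2X}\frac{\lambda(p)\log p}{p^{1+it}}\Big|^2dt=o(1).$$
*If $h\leq X$ and $h/\log^2X\to\infty$, then*
$$\int_X^{2X}\Big|\sum_{x<p\leq x+h}\lambda(p)\log p\Big|^2dx=o(h^2X).$$

This is the range that Selberg's argument gives on RH for $L(s)$. For the zeta function we lose an arbitrarily small power of the logarithm.

**Theorem 2.** *Assume the Lindelöf hypothesis for $\zeta(s)$ and fix $\delta>0$. For $T\leq X/(\log X)^{2+\delta}$ and $(\log X)^{2+\delta}\leq h\leq X$,*
$$\int_{-T}^{T}\Big|\sum_{X<n\leq2X}\frac{\Lambda(n)-1}{n^{1+it}}\Big|^2dt=o(1),\qquad \int_X^{2X}|\psi(x+h)-\psi(x)-h|^2dx=o(h^2X).$$

**Corollary 1.** *On the same hypothesis, $(N,N+(\log N)^{2+\delta}]$ contains a sum of two primes for every large $N$.*

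On RH, Kátai [K] and Montgomery–Vaughan [MV2] obtained the length $C\log^2N$.

The proof of Theorem 2 passes through an unconditional result. The theorems of Matomäki and Radziwiłł [MR1, MR2] rely on small prime factors, and ours needs none.

**Theorem 3.** *Fix $\delta>0$ and $u\geq u_0(\delta)$, let $X$ be large, and put $z=X^{1/u}$. Let $g:\mathbb N\to[-1,1]$ be multiplicative and supported on integers with no prime factor below $z$. For $(\log X)^{2+\delta}\leq h\leq h_1=X^{9/10}$,*
$$\frac1X\int_X^{2X}\Big|\frac1h\sum_{x<n\leq x+h}g(n)-\frac1{h_1}\sum_{x<n\leq x+h_1}g(n)\Big|dx\ll_\delta\frac{(\log u)^{-1/4}}{\log z}.$$

The trivial bound here is $O(1/\log z)$.

*Remark.* A formally verified proof of RH has recently been announced (see [P]). We have not examined it and do not use it. Granting it, the conclusions of Theorem 2 and Corollary 1 follow from [S], and only their deduction from the weaker hypothesis is new. Theorems 1 and 3 are not known consequences of RH for Dirichlet $L$-functions. We obtain no rate in Theorems 1 and 2, and no asymptotic formula for the variance.

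The idea of the proofs is as follows. A combinatorial identity writes our polynomial as an average of products $A_jB_j$, of lengths $e^j$ and $Xe^{-j}$. The sieve shows that each product has bounded mean square, and does the same for the shorter products $A_{j-d}B_j$ when $e^d\leq h/\log^2X$. So $A_jB_j$ can carry mass only where $|A_j|$ is not much smaller than $|A_{j-d}|$. On the critical line this says that $A_j$ has grown by about $e^{d/2}$ over $d$ steps. If a positive proportion of the $j$ contribute at the same $t$, the total growth is a power of $X$, which the Lindelöf hypothesis forbids.

Matomäki and Radziwiłł also compare polynomials of different lengths, by raising the shorter one to a power, and our treatment of large values in Section 6 follows theirs. The use of a sieve inside a mean value is as in Teräväinen [Te]. The reduction in Section 7 is in the spirit of Bombieri's asymptotic sieve [B].

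## 2. Mean value formulae

Put $\mathcal L=\log X$ and $T=X/(H\mathcal L^2)$, where $H\to\infty$ and $H\leq\mathcal L$. Let $u$ be large and fixed, let $z=X^{1/u}$, and let $\rho$ be the indicator of the *rough* integers, those whose least prime factor $P^-(n)$ is at least $z$. Implied constants may depend on the newform and on $\delta$. They depend on $u$ only where indicated. The symbol $o(1)$ refers to $X\to\infty$ with $u$ and the other constant parameters fixed.

### 2.1. Short averages

Write
$$\widehat a(t)=\sum_n\frac{a(n)}{n^{1+it}},\qquad S_Ua(y)=U\sum_{y<n\leq ye^{1/U}}\frac{a(n)}n,\qquad K(v)=\frac{e^{iv}-1}{iv}.$$
As a function of $\log y$, $S_Ua$ has Fourier transform $\widehat a(t)K(t/U)$. Hence
$$\|a\|^2:=\int_0^\infty|S_Ta(y)|^2\frac{dy}y=\int|\widehat a|^2d\mathfrak m,\qquad d\mathfrak m=|K(t/T)|^2\frac{dt}{2\pi}.\tag{1}$$
The mean value theorem gives
$$\int\Big|\sum_{n\leq Y}c_nn^{-it}\Big|^2d\mathfrak m\ll(T+Y)\sum|c_n|^2.\tag{2}$$
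Let $T_0=\exp(\mathcal L^{1/10})$, $T_1=T/\lfloor T/T_0^2\rfloor$ and $\mathcal R=\{T_0\leq|t|\leq X^{5/4}\}$. We compare short and long averages by
$$\|a\|_*=\int_{X/2}^{3X}|S_Ta(y)-S_{T_1}a(y)|\frac{dy}y.$$

**Lemma 2.**

(a) *We have $\|a\|_*\ll X^{-1}\sum_{X/2<n\leq4X}|a(n)|$.*

(b) *If $a$ is supported on $n\asymp X$ and $\sum|a(n)|^2\leq X\mathcal L^{O(1)}$, then $\|a\|_*^2\ll\int_{\mathcal R}|\widehat a|^2d\mathfrak m+o(1)$.*

(c) *If $\sum_{n\leq4X}|a(n)|\ll X$, $h\leq X$ and $hT/X\to\infty$, then*
$$\int_X^{2X}\Big|\sum_{x<n\leq x+h}a(n)-\int_x^{x+h}S_Ta(y)\,dy\Big|dx=o(hX).$$

*Proof.* Part (a) is the triangle inequality. For (b), Cauchy–Schwarz and Plancherel bound $\|a\|_*^2$ by a constant times $\int|\widehat a(t)|^2|K(t/T)-K(t/T_1)|^2dt$. Since $T/T_1$ is an integer, $|K(t/T_1)|\leq|K(t/T)|$. The range $|t|<T_0$ contributes $\mathcal L^{O(1)}T_0^3/T_1^2$. By the mean value theorem, $|t|>X^{5/4}$ contributes $\mathcal L^{O(1)}X^{-1/4}$.

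In (c), the inner integral gives $a(n)$ the weight $(1+O(1/T))1_{x<n\leq x+h}$, unless $n$ is within $O(X/T)$ of an end point, when the weight is $O(1)$. ∎

### 2.2. Sieve weights

We treat $\zeta(s)$ as the case $\lambda\equiv1$. We have $|\lambda(p)|\leq2$ and
$$\sum_{y<p\leq y'}\frac{|\lambda(p)|}p\leq c\log\frac{\log y'}{\log y}+O(1)\qquad(2\leq y\leq y'),\tag{3}$$
with $c=1$ for $\zeta$ and $c=17/18$ for a newform. As in [EMS], the latter follows from $x\leq1+\frac12(x^2-1)-\frac1{18}(x^2-1)^2$ on $[0,2]$. Indeed, by Rankin–Selberg theory and the adjoint lift, $|\lambda(p)|^2-1$ has mean $0$ and mean square at least $1$.

Let $f$ be completely multiplicative, with $f(p)=0$ for $p<\mathcal L$ and $f(p)=\lambda(p)$ otherwise. Then $\sum f(n)n^{-s}=L(s)\sum G(n)n^{-s}$. Comparing Euler factors gives, for fixed $\sigma>1/2$,
$$\sum_n|G(n)|n^{-\sigma}\leq X^{o(1)},\qquad |f(n)|,\,|G(n)|\leq X^{o(1)}\quad(n\leq X^2).\tag{4}$$

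We approximate $\rho$ by a Brun–Hooley sieve [FH]. Put $z_r=z^{2^{-r}}$, and let $\omega^{(r)}(n)$ count the prime divisors of $n$ in $[z_r,z_{r-1})$. For an integer $\tau\geq1$, let $\theta_r(n)$ be the sum of $\mu(d)$ over those $d\mid n$ composed of at most $\tau r^2$ primes from this range. Then $\theta_r=1$ if $\omega^{(r)}=0$, and otherwise $\theta_r=\pm\binom{\omega^{(r)}-1}{\tau r^2}$. Put
$$\theta(n)=\prod_{r\geq1}\theta_r(n)=\sum_{d\mid n}\xi(d).$$
Here $|\xi|\leq1$, and $\xi$ is supported on $d\leq z^{12\tau}$.

If $\theta(n)\neq\rho(n)$, let $r$ be maximal with $\omega^{(r)}(n)>0$. Then $\omega^{(r)}(n)>\tau r^2$, so
$$P^-(n)\geq z_r,\qquad|\theta(n)|\leq\theta(n)^2\leq2^{-\tau r^2}8^{\omega^{(1)}(n)+\dots+\omega^{(r)}(n)}.\tag{5}$$
Consequently $\rho$, $|f\theta|$ and $|f\theta|^2$ are all at most
$$w(n)=\sum_{r\geq0}2^{-r^2}32^{\Omega(n)}1_{P^-(n)\geq y_r},\qquad y_r=\max(z_r,\mathcal L).$$

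**Lemma 3.** *For $N\geq z$,*
$$\sum_{n\leq N}|f\rho|(n)\ll\frac N{\log N}\Big(\frac{\log N}{\log z}\Big)^c,\qquad\sum_{n\leq N}|f(n)|\,|\theta(n)-\rho(n)|^2\ll\frac{2^{-\tau}N}{\log z}.$$
*The same holds with $f$ and $c$ replaced by $1$. If also $N\leq X^2$, then $\sum_{n\leq N}w(n)\ll_uN/\mathcal L$.*

*Proof.* Let $v\geq0$ be multiplicative, with $v(p)$ and $\sum_{p,k\geq2}v(p^k)p^{-k}\log p^k$ bounded. Then
$$\sum_{n\leq N}v(n)\ll\frac N{\log N}\exp\sum_{p\leq N}\frac{v(p)}p$$
by [T, Theorem III.3.5]. Apply this for each $r$, using (3) and (5). The resulting factor $2^{O(r)}$ is absorbed by $2^{-\tau r^2}$ or $2^{-r^2}$. ∎

### 2.3. A single product

**Proposition 4.** *Let $\alpha\ll_u\mathcal L(|f\theta|+\rho)$ and $\beta\ll_u\mathcal L\rho$ be supported on integers of sizes $\asymp M$ and $\asymp N$, where $M,N\gg z$ and $MN\ll X$. Put $\gamma=u^{-3}$, and suppose that $MN\leq X^{1-\gamma}$ or $|\log(M/N)|\geq\gamma\mathcal L$. Then*
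$$\|\alpha*\beta\|^2\ll_u1+\frac X{HMN}.$$

*Proof.* Constants here depend on $u$. With $a=\alpha*\beta$ and $Y=MN$, expanding (1) gives
$$\|a\|^2\ll\frac T{Y^2}\sum_{|k|\ll Y/T}\sum_n|a(n)a(n+k)|.$$
An integer of size $O(X)$ has $O(1)$ rough divisors. So $\sum|a(n)|^2\ll\mathcal L^2Y$ by Lemma 3, and $k=0$ contributes $O(X/(HY))$.

If $Y\leq X^{1-\gamma}$ there are no other terms. Otherwise bound both sequences by $O(\mathcal Lw)$ and suppose, by symmetry, that $N\geq MX^\gamma$. For $m,m'\asymp M$ in the support of $w$ and $0<|k|\ll\mathcal L^3$, we claim that
$$\sum_{\substack{n,n'\asymp N\\mn-m'n'=k}}w(n)w(n')\ll\frac{N\,(m,m')}{M\mathcal L^2}\Big(\frac{|k|}{\varphi(|k|)}\Big)^2.\tag{6}$$
The sum is empty unless $(m,m')\mid k$. Also $mm'/\varphi(mm')\ll1$, because $P^-(mm')\geq\mathcal L$. Summing (6) over $k$, and then over $m,m'$, therefore shows that the terms $k\neq0$ contribute $O(1)$.

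To prove (6), write $n,n'$ as linear forms in an integer $v$ which ranges over an interval of length $V\asymp N(m,m')/M\gg X^\gamma$. With $C=32^2$,
$$w(n)w(n')\ll\sum_{r\geq0}2^{-r^2}\big(C^{\Omega(n)}+C^{\Omega(n')}\big)1_{P^-(nn')\geq y_r}.$$
We treat $C^{\Omega(n)}$, the other term being identical. The content $c_0$ of the form $n$ divides $k$, so $\Omega(c_0)\leq4$ in any nonzero term.

Let $b=\lceil4/\gamma\rceil$, and let $d$ be the product of the $\lfloor\Omega(n/c_0)/b\rfloor$ smallest prime factors of $n/c_0$, counted with multiplicity. Then $d\leq X^{\gamma/3}$, $P^-(d)\geq y_r$ and $C^{\Omega(n)}\ll C^{b\Omega(d)}$. Given $d$, the variable $v$ lies in at most one class modulo $d$. It also avoids two classes modulo each prime $p<\min(y_r,X^{\gamma/2})$ with $p\nmid mm'k$. By the upper bound sieve there are
$$\ll\frac Vd\,\frac{4^r}{\mathcal L^2}\Big(\frac{|k|}{\varphi(|k|)}\Big)^2$$
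such $v$. Finally, $\sum_dC^{b\Omega(d)}/d\leq\prod_{y_r\leq p\leq X}(1-C^b/p)^{-1}\ll2^{O(r)}$. Summing over $r$ gives (6). ∎

## 3. Comparison of lengths

The following proposition is used in all three theorems.

**Proposition 5.** *Fix $\kappa>0$, and let $\mathcal J$ be a set of integers in an interval of length $O(\mathcal L)$. Suppose that the functions $A_j,B_j$ satisfy*
$$\int|A_iB_j|^2d\mathfrak m\ll1+e^{\kappa(j-i)}/H\qquad(i\leq j;\ i,j\in\mathcal J).\tag{7}$$
*Then there are sets $\mathcal G_j\subset\mathbb R$ with the following properties, both uniform.*

(a) *We have $\int_{\mathbb R\setminus\mathcal G_j}|A_jB_j|^2d\mathfrak m=o(1)$.*

(b) *For every $t$ and $0<U\leq V$, the number of $j$ with $t\in\mathcal G_j$ and $U\leq e^{\kappa j}|A_j(t)|^2\leq V$ is at most $\kappa^{-1}\log(V/U)+o(\mathcal L)$.*

*Proof.* Put $D=\lfloor\kappa^{-1}\log H\rfloor$, so that $D\to\infty$. Let $\mathcal G_j$ be the set where
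$$|A_i|^2\leq D(j-i)^2\big(1+e^{\kappa(j-i)}/H\big)|A_j|^2\quad\text{for all }i<j\text{ in }\mathcal J.\tag{8}$$
By (7), the integral of $|A_jB_j|^2$ over the set where (8) fails for a given $i$ is $O(D^{-1}(j-i)^{-2})$. Summing over $i$ proves (a).

For (b), list the indices in increasing order and keep every $D$th one, say $j_0<\dots<j_r$. The original list has at most $(r+1)D$ members, and we may assume $r\geq1$. The gaps $d_l=j_l-j_{l-1}$ are at least $D$. Writing $a_j=e^{\kappa j}|A_j(t)|^2$, we find from (8) that
$$a_{j_{l-1}}\leq2Dd_l^2e^{-\kappa D}a_{j_l}.$$
Multiplying these inequalities gives
$$\kappa rD\leq\log(V/U)+r\log2D+2\sum_l\log d_l.$$
Since $\sum d_l\ll\mathcal L$ and $r\ll\mathcal L/D$, concavity shows that the last two terms are $O(\mathcal LD^{-1}\log D)=o(\mathcal L)$. ∎

## 4. Sums over primes: proof of Theorem 1

Choose a smooth $\phi\geq0$, supported in $(-1,1)$, with $\sum_j\phi(v-j)=1$. Let $\tau_0$ be a large integer, $J_0=2000\tau_0\log z$ and $Z=e^{J_0+1}$. We take $u$ so large that $Z\leq X^{1/\sqrt u}$. In the identity
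$$f\rho\Lambda(n)=\sum_{\ell m=n}f\rho(\ell)\log\ell\cdot f\rho\mu(m),\tag{9}$$
the small values of $\ell$ contribute
$$a_0(n)=f\rho(n)\sum_{\ell m=n}\mu(m)\log\ell\sum_{j<J_0}\phi(\log\ell-j).$$

**Proposition 6.** *On the Lindelöf hypothesis for $L(s)$, where $L$ is $\zeta$ or the $L$-function of the newform,*
$$\|f\rho\Lambda-a_0\|_*\ll\tau_02^{-\tau_0}+u^{-1}+o(1).$$

We treat separately the terms of (9) with $m>1$ and with $m=1$.

### 4.1. The terms $m>1$

By Lemmas 2(a) and 3, the piece with weight $\phi(\log\ell-j)$ has $\|\cdot\|_*\ll j/\log^2z$. Discarding the $j$ with $|j-\mathcal L/2|<\gamma\mathcal L$ thus costs $O(1/u)$. For the other $j\geq J_0$, replace $\rho(\ell)$ by $\theta(\ell)$ with $\tau=\lfloor j/(2000\log z)\rfloor$. This costs
$$\ll\sum_{j\geq J_0}\frac{j2^{-\tau}}{\log^2z}\ll\tau_02^{-\tau_0}.$$

Only $O(u)$ values of $\tau$ occur, so fix one and let $\mathcal J$ be the corresponding set of $j$. Put
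$$\alpha_j(\ell)=f\theta(\ell)\,\phi(\log\ell-j)\log\ell.$$
Let $\beta_j$ be $\mathcal Lf\rho\mu$ restricted to $\max(z,Xe^{-j}/6)\leq m\leq12Xe^{-j}$, omitting $j$ if this range is empty. Write $A_j=\widehat\alpha_j$ and $B_j=\widehat\beta_j$. By Lemma 2(b), it suffices to prove
$$\int_{\mathcal R}\Big|\frac1{\mathcal L}\sum_{j\in\mathcal J}A_jB_j\Big|^2d\mathfrak m=o(1).\tag{10}$$
For $i\leq j$ in $\mathcal J$, either $j-i\geq\gamma\mathcal L$ or $|i+j-\mathcal L|\geq\gamma\mathcal L$. Proposition 4 therefore gives (7) with $\kappa=1$.

Fix a small $\eta>0$ and put
$$\Xi(s)=\sum_df(d)\xi(d)d^{-s},\qquad E(t)=\int|\Xi(\tfrac12+\eta+it+iv)|^2\frac{dv}{1+v^2}.$$
The Dirichlet series of $f\theta$ is $\Xi(s)\sum f(n)n^{-s}$. Apply Mellin inversion to $A_j$ and move the contour so that this series is evaluated on $\Re s=\frac12+\eta$. The pole, if present, contributes $O(\mathcal L^2/|t|)$. By (4), the Lindelöf hypothesis and Cauchy–Schwarz, the remaining integral is $O(e^{-j/2}X^{5\eta/2}E(t)^{1/2})$ for $t\in\mathcal R$. Hence, for large $X$,
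$$|A_j(t)|\leq\mathcal L^3/|t|\qquad\text{or}\qquad e^j|A_j(t)|^2\leq X^{6\eta}E(t).$$
Since $B_j\ll_u1$, the first case contributes $O_u(\mathcal L^6/T_0)$ to $\int_{\mathcal R}|A_jB_j|^2d\mathfrak m$.

The function $E(t)$ may be large, but it also provides a lower bound. The polynomial $\Xi B_j$ has length $O(X)$, so (2) and the divisor bound give
$$e^{-j}\int E\,|B_j|^2d\mathfrak m\leq X^{o(1)}.$$
The set where $e^j|A_j|^2<X^{-\eta}E$ therefore contributes $o(1)$ as well.

Call $j$ *active* at $t$ if $t\in\mathcal G_j$ and $X^{-\eta}E(t)\leq e^j|A_j(t)|^2\leq X^{6\eta}E(t)$. By the above and Proposition 5(a), the inactive terms contribute $o(1)$ to (10). By Proposition 5(b), at most $8\eta\mathcal L$ indices are active at any $t$. By Cauchy–Schwarz they contribute
$$\ll\frac\eta{\mathcal L}\sum_j\int|A_jB_j|^2d\mathfrak m\ll_u\eta.$$
As $\eta$ is arbitrary, (10) follows.

### 4.2. The term $m=1$

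This term is $f\rho\log$. Take $\tau=\lfloor u/2000\rfloor$, and let $c_1$ be the mean of $\theta$. Put $b=f\theta$ for a newform and $b=\theta-c_1$ for $\zeta$. Since $S_U1=1+O(U/X)$, Lemmas 2(a) and 3 give
$$\|f\rho\log-\mathcal Lb\|_*\ll u^{-1}+o(1).$$

Let $h=\lfloor\mathcal L^{3/2}\rfloor$. Shifting the argument of $\mathcal Lb$ by at most $h$ changes it by $O_u(hT/X)=o(1)$ in $\|\cdot\|_*$. By Lemma 2(a) and Cauchy–Schwarz, we shall have $\|\mathcal Lb\|_*=o(1)$ once we show
$$\sum_{X/2<n\leq4X}\Big|\sum_{k\leq h}b(n+k)\Big|^2\ll_u\frac{Xh\log\mathcal L}{\mathcal L}.\tag{11}$$

For $\zeta$, write $\theta(n)=\sum_{q\leq z^{12\tau}}c_q\sum_{(a,q)=1}e(an/q)$. Parseval and Lemma 3 give $\sum\varphi(q)c_q^2\ll1/\log z$. Also
$$\sum_{0<a<q}\Big|\sum_{k\leq h}e(ak/q)\Big|^2\leq qh\ll\varphi(q)h\log\mathcal L.$$
This gives the required mean over a period. Expanding $\theta$ as a divisor sum shows that the error in passing to (11) is $O(X^{1/10})$.

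For a newform, let $W$ be smooth, with $1_{[1/2,5]}\leq W\leq1_{[1/4,8]}$. By Harcos [Ha, Theorem 1], uniformly in $d,d',k\geq1$,
$$\sum_{dm-d'm'=k}\lambda(m)\overline{\lambda(m')}W(dm/X)W(d'm'/X)\ll X^{19/20}.$$
Now $b=\lambda*G*(f\xi)$. By (4), restricting $G$ to $[1,X^{1/200}]$ changes $b$ on $[1,8X]$ by $X^{1-1/800+o(1)}$ in $\ell^1$, and both sequences are $X^{o(1)}$ pointwise. The truncated $G*(f\xi)$ is supported below $X^{0.011}$. Hence, for $k\neq0$,
$$\sum_nb(n)\overline{b(n+k)}W(n/X)W((n+k)/X)\ll X^{0.999}.$$
For $k=0$ the sum is $O_u(X/\mathcal L)$ by Lemma 3. This proves (11) and Proposition 6. ∎

### 4.3. Completion of the proof

For a newform, Lemma 3 gives
$$\sum_{n\leq4X}|a_0(n)|\ll\log Z\sum_{\ell\leq Z}\frac{|f\rho(\ell)|}\ell\cdot\frac{Xu^{17/18}}{\mathcal L}\ll\tau_0^2u^{-1/18}X.$$
Let $a(p)=\lambda(p)\log p$, with $a=0$ off the primes. Higher prime powers are negligible. Taking first $\tau_0$ and then $u$ large in Proposition 6, we obtain $\|a\|_*=o(1)$.

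The prime number theorem for $L(s)$ gives $\sum_{p\leq y}a(p)\ll y\exp(-c'\sqrt{\log y})$ for some $c'>0$ [IK, Chapter 5]. Thus $S_{T_1}a=o(1)$, and so $S_Ta=o(1)$ in mean on $[X/2,3X]$.

The upper bound sieve for prime triples gives, as in [G],
$$\int_{X/2}^{3X}(\psi(x+h)-\psi(x))^3dx\ll h^3X\qquad(\mathcal L\leq h\leq X).\tag{12}$$
By Cauchy–Schwarz, $S_Ta=o(1)$ in mean square too. Applying (1) to $a1_{(X,2X]}$ proves the first assertion of Theorem 1, since $H$ may grow arbitrarily slowly. For the second, take $H=\min(\mathcal L,\sqrt h/\mathcal L)$ and use Lemma 2(c) and (12). ∎

## 5. Correlations of prime factors

For $\zeta$ the sequence $a_0$ is not small, and we need cancellation. From now on $H=\mathcal L^{\delta/2}$, where we may assume $\delta\leq1$, and $u$ is large in terms of $\delta$. Put
$$\kappa=(\log u)^{-1/2},\qquad P_j=e^{\kappa j},\qquad\mathcal J=\{j:X^{u^{-1/2}}\leq P_j\leq X^{u^{-1/4}}\}.$$
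Let $\mathcal P_j$ be the set of primes in $(P_j,P_{j+1}]$, and let $\omega_j(n)$ count those dividing $n$. Then
$$\sigma_j:=\sum_{p\in\mathcal P_j}\frac1p\sim\frac1j,\qquad\Sigma:=\sum_{j\in\mathcal J}\sigma_j\asymp\kappa^{-2}.$$

The next result is a form of Elliott's dual Turán–Kubilius inequality [E] for the rough numbers in a typical short interval. We prove it by a trace calculation. Such calculations for divisibility operators go back to Helfgott and Radziwiłł [HR].

**Proposition 7.** *If $a$ is supported on $[X/4,10X]$ and $|a|\leq\rho\log z$, then*
$$\|a\|\ll1,\qquad\sum_{j\in\mathcal J}\sigma_j\|a\cdot(\omega_j/\sigma_j-1)\|^2\ll1.$$

*Proof.* Let $\nu=\theta^2$ with $\tau=1$, let $h=\lceil12X/T\rceil$, and let $V=h/\log z$. Let $\mathbf x(n)$ be the vector with entries $x_j(n)=(\omega_j(n)-\sigma_j)/\sqrt{\sigma_j}$. Its covariance matrix $\mathbf D$ over a period is diagonal, with entries in $[0,1]$. For integers $y$, put
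$$V_y=\sum_{k\leq h}\nu(y+k),\qquad\mathbf Y_y=\sum_{k\leq h}\nu(y+k)\big(\mathbf x(y+k)\mathbf x(y+k)^{\mathsf T}-\mathbf D\big).$$
If $c_n$ is supported on the rough integers in $(y,y+h]$, duality gives
$$\sum_j\Big|\sum_nc_nx_j(n)\Big|^2\leq(V_y+\|\mathbf Y_y\|_{\rm op})\sum|c_n|^2.$$
Apply this with $c_n=Ta(n)/n$ on each interval occurring in $S_T$, so that $\sum|c_n|^2\ll V_y/V^2$. Let $\mathbb E$ denote the mean over $y\leq10X$, and fix an even $q>4/\delta$. Both assertions then follow from
$$\mathbb EV_y^2\ll V^2,\qquad\mathbb E\operatorname{tr}\mathbf Y_y^q=o(V^q).\tag{13}$$

Expand these expressions into divisibility conditions. For large $u$ the coefficients have total size at most $X^{1/2}$. So, with error $O(X^{-1/2})$, we may take the residues of $y$ modulo distinct primes to be independent and uniform. The weights $\nu$ are then independent of the vectors $\mathbf x$.

We may also treat the events $p\mid y+k$ with $p\geq z$ as independent for different $k$. This affects only monomials in which one prime occurs with two values of $k$, and costs $O(\mathcal L^{O(1)}/z)$.

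Suppose that $k_1,\dots,k_q$ take $l$ distinct values, and let $\Delta$ be the product of the positive differences of those values. Let $\Omega_r$ count the primes in $[z_r,z_{r-1})$ dividing $\prod(y+k_i)$. Then
$$\prod_i\theta_r(y+k_i)^2\leq1_{\Omega_r=0}+2^{-r^2}(2\cdot4^q)^{\Omega_r}.$$
Since $\mathbb E\Omega_r\ll_q1$, the right side has mean at most $e^{-\mathbb E\Omega_r}(1+O_q(2^{-r^2}))$. Multiplying over $r$ gives
$$\mathbb E\prod_i\nu(y+k_i)\ll_q(\log z)^{-l}(\Delta/\varphi(\Delta))^l.$$
By Hölder's inequality, the sum of this over all such tuples is $O_q(V^l)$. The same calculation with two factors gives the first part of (13).

It remains to bound
$$\mathbb E\operatorname{tr}\prod_{i=1}^q\big(\mathbf x(y+k_i)\mathbf x(y+k_i)^{\mathsf T}-\mathbf D\big).$$
This vanishes unless every $k_i$ is repeated, so $l\leq q/2$. Expand the product, and consider a term with $v\geq1$ factors $\mathbf x\mathbf x^{\mathsf T}$, involving $l'$ distinct values of $k$. Note that $v-l'\leq q-l$. After relabelling, its trace is a sum, with bounded coefficients, of products
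$$\prod_{i=1}^vx_{j_i}(y+k_i)\,x_{j_{i+1}}(y+k_i),\qquad j_{v+1}=j_1.$$

Such a product has mean zero unless each of its $E$ distinct pairs $(j,k)$ occurs at least twice. In that case the mean is $O_u(\mathcal L^{v-E})$, because $\mathbb E|x_j|^m\ll_{u,m}\mathcal L^{m/2-1}$ for $m\geq2$. The pairs form a connected bipartite graph, so at most $E+1-l'$ distinct $j$ occur. The term is therefore $O_u(\mathcal L^{v+1-l'})=O_u(\mathcal L^{q+1-l})$. This bound also holds when $v=0$.

As $V\gg\mathcal L^{1+\delta/2}$, we conclude that
$$\mathbb E\operatorname{tr}\mathbf Y_y^q\ll_u\sum_{l\leq q/2}V^l\mathcal L^{q+1-l}\ll V^q\mathcal L^{1-\delta q/4}=o(V^q).\qquad∎$$

## 6. Rough numbers: proof of Theorem 3

**Proposition 8.** *Suppose that $|a|\leq\rho\log z$, and that $a(pn)=g(p)a(n)$ whenever $p>X^{1/\sqrt u}$ and $p\nmid n$, where $g(p)\in[-1,1]$. Then $\|a\|_*\ll(\log u)^{-1/4}$.*

*Proof.* With $W$ as in §4.2, put
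$$F_Y(t)=\sum_n\frac{a(n)W(n/Y)}{n^{1+it}},\qquad A_j(t)=\frac1{\sigma_j}\sum_{p\in\mathcal P_j}\frac{g(p)}{p^{1+it}},\qquad B_j=F_{X/P_j}.$$

*Factorisation.* The coefficient of $n^{-1-it}$ in $A_jB_j$ is supported on $[X/4,10X]$ and equals
$$a(n)\frac{\omega_j(n)}{\sigma_j}\big(W(n/X)+O(\kappa)\big),$$
unless $p^2\mid n$ for some $p\in\mathcal P_j$. These exceptions have $\|\cdot\|^2\leq\mathcal L^{O(1)}/z$ by (2). Apply Proposition 7 to $a(n)W(n/X)$ and to $1_{[X/4,10X]}\rho\log z$. This gives
$$\sum_j\sigma_j\int|F_X-A_jB_j|^2d\mathfrak m\ll1+\kappa^2\Sigma\ll1.$$
The set $\mathcal J$ contains $\gg\log u$ disjoint blocks $(J,100J]$, each with $J\gg_u\mathcal L$. For one of them,
$$\frac1J\sum_{J<j\leq100J}\int|F_X-A_jB_j|^2d\mathfrak m\ll\kappa^2.\tag{14}$$

*A pointwise bound.* Let $t\in\mathcal R$. The Vinogradov–Korobov region gives $\sum_{p\in\mathcal P_j}p^{-1-2it}=o(\sigma_j)$. Since $g$ is real, Cauchy–Schwarz shows that
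$$|A_j(t)|^2\leq\max_\vartheta\frac1{\sigma_j}\sum_{p\in\mathcal P_j}\frac{\cos^2(t\log p+\vartheta)}p=\frac12+o(1).$$
For $X^{1/2}\leq Y\leq X$, expanding into divisibility conditions as in Section 5 gives
$$\sum_{n\leq8Y}\nu(n)\Big(\sum_j\omega_j(n)-\Sigma\Big)^2\ll\frac{\Sigma Y}{\log z}.$$
Hence, by Cauchy–Schwarz and the formula for the coefficients,
$$F_Y(t)=\sum_j\frac{\sigma_j}\Sigma A_j(t)F_{Y/P_j}(t)+O(\kappa).$$
Iterate this $\lfloor u^{1/4}/4\rfloor$ times, using $|A_j|\leq3/4$ and finally $F_Y\ll1$. We obtain $B_j(t)\ll\kappa$ on $\mathcal R$.

*Large values.* We claim that
$$\int_{\mathcal R\cap\{|A_j|>P_j^{-1/20}\}}|A_jB_j|^2dt\ll\kappa.\tag{15}$$
It suffices to bound the sum over a $1$-spaced subset $\mathcal T$ of this region. Choose $k=O_u(1)$ with $X^{5/4}\leq P_j^k<X^{5/4}P_j$. The discrete mean value theorem, applied to $A_j^k$, gives $|\mathcal T|\leq P_j^{k/10}\mathcal L^{O_u(1)}\leq X^{1/7}$. The Halász–Montgomery inequality [IK, Theorem 9.6] now gives
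$$\sum_{t\in\mathcal T}|B_j(t)|^2\ll\Big(\frac X{P_j}+|\mathcal T|X^{5/8}\Big)\mathcal L\cdot\frac{\mathcal LP_j}X\ll\mathcal L^2.$$
This disposes of the points with $|A_j|\leq\mathcal L^{-2}$.

On the remaining set $\mathcal T'$, the version of that inequality for primes [MR1, Lemma 11] gives
$$\sum_{t\in\mathcal T'}|A_j(t)|^2\ll\frac{1+|\mathcal T'|\exp(-\mathcal L^{1/4})}{\sigma_j\log P_j}.$$
The term involving $|\mathcal T'|$ can be absorbed on the left, and $\sigma_j\log P_j\sim\kappa$. The sum is thus $O(1/\kappa)$. Since $B_j\ll\kappa$, (15) follows.

*Comparison of lengths.* Proposition 4 gives (7). Call $j\in(J,100J]$ *active* at $t$ if $t\in\mathcal G_j$ and $1\leq P_j|A_j(t)|^2\leq P_j^{9/10}$. By Proposition 5(b), at most $90J+o(\mathcal L)$ indices are active. So at least $8J$ are inactive, and
$$|F_X(t)|^2\leq\frac1{4J}\sum_{J<j\leq100J}\Big(|F_X-A_jB_j|^2+|A_jB_j|^21_{j\text{ inactive}}\Big).$$
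By (2), the set where $P_j|A_j|^2<1$ contributes $O(\mathcal LT/X+\mathcal L/P_j)=o(1)$ to $\int|A_jB_j|^2d\mathfrak m$. Together with (14), (15) and Proposition 5(a), this gives $\int_{\mathcal R}|F_X|^2d\mathfrak m\ll\kappa$. Lemma 2(b) completes the proof. ∎

For Theorem 3, take $a=g\log z$. The function $S_{T_1}a$ varies by $o(1)$ over distances up to $X^{9/10}$. By Lemma 2(c) and Proposition 8, the averages of $a$ over $(x,x+h]$ and over $(x,x+h_1]$ both differ from $S_{T_1}a(x)$ by $O((\log u)^{-1/4})$ in mean. ∎

## 7. Proof of Theorem 2

Here $f\rho=\rho$. Only divisors $\ell\leq Z$ occur in $a_0$, so $a_0(pn)=-a_0(n)$ for $p>Z$ and $p\nmid n$. Also, by Lemma 3,
$$\sum_{n\leq4X}a_0(n)^2\ll\log^2Z\sum_{\ell,\ell'\leq Z}\frac{\rho(\ell\ell')X}{[\ell,\ell']\log z}\ll\tau_0^5X\log z.$$
By Lemma 2(a), replacing $a_0$ by zero wherever $|a_0|>\tau_0^6\log z$ therefore costs $O(1/\tau_0)$. It also preserves the relation $a_0(pn)=-a_0(n)$. Propositions 6 and 8 now give
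$$\|\Lambda\|_*\ll\tau_0^{-1}+\tau_0^6(\log u)^{-1/4}+o(1).$$
Taking first $\tau_0$ and then $u$ large, we find $\|\Lambda\|_*=o(1)$.

The prime number theorem with the classical error term gives $S_{T_1}\Lambda=1+o(1)$. Hence $S_T(\Lambda-1)=o(1)$ in mean on $[X/2,3X]$. Both assertions follow from (1), (12) and Lemma 2(c), as in §4.3. ∎

For Corollary 1, take $X=N/3$ and $h=\frac12(\log N)^{2+\delta}$, and apply Theorem 2 with $\delta/2$. The set of $x\in[X,2X]$ for which $(x,x+h]$ contains no prime has measure $o(X)$. So for some $x$ both $(x,x+h]$ and $(N-x,N-x+h]$ contain primes, and their sum lies in $(N,N+2h]$. ∎
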